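\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\pf}{\pitchfork}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A CAT(0) Group with Intermediate Divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group acting properly and cocompactly on a $\CAT(0)$ square complex whose divergence lies between $r^{c\log r}$ and $r^{C\log r}$. Hence the divergence of a $\CAT(0)$ group can be superpolynomial and subexponential, and a cocompactly cubulated group can be neither strongly thick nor relatively hyperbolic. The complex contains rescaled copies of itself, and the long projections between these copies are periodic.
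\end{abstract}

\maketitle

\section{Introduction}
Divergence measures the length of a path that has to go around a large ball. Gromov expected it to be linear or exponential in nonpositive curvature \cite{Gro93}. Gersten turned it into a quasi-isometry invariant and found a $\CAT(0)$ group with quadratic divergence \cite{Ger94}. Later, Macura and Behrstock--Dru\c{t}u independently realized every degree.

\begin{thm}[\cite{Mac13,BD14}]
For each positive integer $n$, some $\CAT(0)$ group has divergence $r^n$.
\end{thm}

Two mechanisms account for the familiar examples. A strongly thick group has polynomially bounded divergence \cite[Corollary~4.17]{BD14}, and a one-ended relatively hyperbolic group has at least exponential divergence \cite{Sis12}. Infinite Coxeter groups are either thick or relatively hyperbolic \cite{BHS17}, and a one-ended right-angled Coxeter group has divergence that is exactly polynomial or exponential \cite{Lev22}.

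Behrstock and Dru\c{t}u asked which functions occur as the divergence of a $\CAT(0)$ group \cite[Question~1.4]{BD14}. Brady and Tran record as open whether anything other than a polynomial or an exponential occurs \cite[Question~1.1]{BT22}. They constructed finitely presented groups with divergence $r^\alpha$ and $r^n\log r$, including subgroups of $\CAT(0)$ groups \cite{BT21,BT22}. Those groups are not $\CAT(0)$, and their divergence is polynomially bounded. Gruber and Sisto found groups whose divergence lies in the gap between polynomial and exponential functions \cite{GS18}, but these are not finitely presented. We show that this gap contains the divergence of a $\CAT(0)$ group. The functions $\delta_\rho$ are recalled in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:main}
There are a group $G$ acting properly and cocompactly on a one-ended $\CAT(0)$ square complex $X$, and constants $0<c<C$, such that for every $\rho\in(0,1/2]$ the divergence of $X$ satisfies
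\[
r^{c\log r}\leq \delta_\rho(r)\leq r^{C\log r}
\]
for all sufficiently large $r$.
\end{thm}

Together with the two results quoted above, this shows that the dichotomy for Coxeter groups does not extend to cubulated groups.

\begin{cor}
There is a one-ended cocompactly cubulated group that is neither strongly thick of any order nor hyperbolic relative to proper subgroups.
\end{cor}

Our use of projections resembles that of Li \cite{Li26}. In a graph of virtually special cube complexes with cyclonormal edges, he shows that long overlaps between edge spaces, as measured by projections, are confined to finitely many types of periodic quasilines. He then follows a long geodesic through successive projections to prove finite stature. We arrange the same behavior for a family of convex subcomplexes of $X$ that are \emph{copies of $X$ itself}, scaled by $13$ (Proposition~\ref{prop:overlap}), and we follow a path through successive projections to estimate its length. The periodic overlaps join the copies into a connected network. A path can thus go around a ball of radius $r$ by going around $O(r)$ balls in the copies, which are smaller after rescaling. Conversely, long overlaps occur only along these lines, so a path cannot do much better. Each of the roughly $\log r$ scales contributes a power of $r$.

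The copies are produced by a hierarchical tile set in the spirit of Robinson \cite{Rob71} and of the self-simulating tile sets of Durand--Romashchenko--Shen \cite{DRS12}. Kari and Papasoglu \cite{KP99} used hierarchical tiles to build nonpositively curved square complexes. Our upper bound adapts the network estimate of \cite{BD14}, and our lower bound is related to the hyperplane arguments of Levcovitz \cite{Lev18}.

The group $G$ has torsion, and we do not determine the optimal constants in Theorem~\ref{thm:main}. We also leave the following open.

\begin{ques}
Can a virtually compact special group have superpolynomial and subexponential divergence?
\end{ques}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} recalls projections and divergence. Section~\ref{sec:complex} constructs $X$ and a family of convex subcomplexes called pieces. Section~\ref{sec:rect} shows that the pieces account for all large flat rectangles, and Section~\ref{sec:proj} describes the projections between pieces. Theorem~\ref{thm:main} is proved in Section~\ref{sec:div}.

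\section{Preliminary}\label{sec:prelim}
\subsection{Square complexes and projection}
Let $X$ be a $\CAT(0)$ square complex whose edges are divided into horizontal and vertical ones, alternating around each square. Paths are edge paths, and distances are measured in the $1$-skeleton. Distinct hyperplanes dual to edges of the same direction are disjoint. A map of $\CAT(0)$ square complexes that embeds each link as an induced subgraph is an embedding with convex image.

A \emph{rectangle} is a subcomplex isomorphic to a product of two segments. Rectangles are convex, since links are bipartite. A \emph{row} is a rectangle of height one, and a \emph{column} is a rectangle of width one. A \emph{straight segment} is a horizontal side of a row or a vertical side of a column. A row along a given segment is determined by any one of its squares.

For a convex subcomplex $A$, let $\Pi_A$ be the nearest point projection to $A$. It is $1$-Lipschitz. A hyperplane separates $\Pi_A(x)$ from $\Pi_A(y)$ exactly when it crosses $A$ and separates $x$ from $y$. It separates $x$ from $\Pi_A(x)$ exactly when it separates $x$ from $A$. Following \cite{Li26}, we write $A\pf B=\Pi_A(B)$.

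\begin{thm}[Bridge Theorem; see {\cite[Lemma~2.18]{CFI16}, \cite[Section~3]{Li26}}]\label{thm:bridge}
Let $A,B$ be convex subcomplexes. The hyperplanes crossing $A\pf B$ are those crossing both $A$ and $B$. There is a convex subcomplex $(A\pf B)\times I$, where $I$ is the convex hull of two vertices at distance $d(A,B)$, whose fibers over these two vertices are $A\pf B$ and $B\pf A$.
\end{thm}

We say that $A$ \emph{carries} a geodesic $\alpha$ if every hyperplane crossing $\alpha$ crosses $A$. Two straight segments are \emph{parallel} if they cross the same hyperplanes. The segments parallel to a straight segment $\alpha$ span a convex subcomplex $\alpha\times T$, where $T$ is a tree. We call it the \emph{parallel set} of $\alpha$.

\subsection{Divergence}
For $0<\rho\leq1$ and a positive integer $r$, let $\delta_\rho(r)$ be the supremum, over vertices $o,x,y$ with $d(o,x)=d(o,y)=r$, of the length of a shortest path from $x$ to $y$ outside the open ball $B(o,\rho r)$. The family $\{\delta_\rho\}$ is the \emph{divergence}. Up to linear changes of $r$, $\rho$ and the values, it is a quasi-isometry invariant \cite{Ger94}. So the bounds in Theorem~\ref{thm:main} pass from $X$ to $G$.

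\section{The complex and its pieces}\label{sec:complex}
\subsection{Tokens and tiles}
There are five \emph{species} $\kappa$, each with two offsets:
\[
\begin{array}{c|ccccc}
\kappa&0&1&2&3&4\\ \hline
h(\kappa)&0&3&4&5&6\\
h'(\kappa)&0&4&3&5&6
\end{array}
\]
A \emph{phase} is an element of $\bZ/13$. The phases $1,12$ are \emph{marginal}, and $2,\dots,11$ are \emph{interior}. Let $\Sigma=\{1,\dots,12,0_1,\dots,0_4\}$. For a nonzero phase $k$, put $\sigma(\kappa,k)=k+h(\kappa)$ modulo $13$, with the value $0$ replaced by $0_\kappa$. Define $\sigma'(\kappa,k)\in\Sigma$ in the same way using $h'$.

We use the following formal symbols, where $x,y\in\bZ/4$ and $\sigma\in\Sigma$.
\begin{itemize}
\item The \emph{vertical tokens} are the \emph{inner} tokens $t(\kappa,k,l;y)$, with $1\leq k\leq12$ and $1\leq l\leq 11$, and the \emph{side} tokens $a(\sigma;y)$.
\item The \emph{horizontal tokens} are the inner tokens $s(\kappa,k,l;x)$, with $1\leq k\leq11$ and $1\leq l\leq 12$, and the side tokens $b(\sigma;x)$.
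\end{itemize}

\begin{defn}
Let $v=(x,y)\in\bZ^2$. A \emph{tile at $v$} is a triple $\tau=(\kappa,k,l)$ with $1\leq k,l\leq12$. We call $k$ and $l$ its first and second phases. The tile contains four tokens:
\[
\begin{array}{lll}
\text{north:}& t(\kappa,k,l;y),&\text{or }a(\sigma(\kappa,k);y+1)\text{ if }l=12;\\
\text{south:}& t(\kappa,k,l-1;y-1),&\text{or }a(\sigma(\kappa,k);y-1)\text{ if }l=1;\\
\text{east:}& s(\kappa,k,l;x),&\text{or }b(\sigma'(\kappa,l);x+1)\text{ if }k=12;\\
\text{west:}& s(\kappa,k-1,l;x-1),&\text{or }b(\sigma'(\kappa,l);x-1)\text{ if }k=1.
\end{array}
\]
The tokens $a(\sigma;y)$ and $b(\sigma;x)$ are \emph{inert} at $v$, and all other tokens are \emph{active}. An active token lying in no tile at $v$ is \emph{foreign} at $v$.
\end{defn}

Thus $t(\kappa,k,l;y)$ is not foreign exactly at heights $y,y+1$, and $a(\sigma;y)$ is not foreign exactly at heights $y-1,y,y+1$, modulo $4$. An inner token lies in at most one tile at $v$.

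Identifying the north and south tokens of each tile, and likewise the east and west tokens, divides the active tokens at $v$ into \emph{classes}. Let $A(\tau)$ and $B(\tau)$ be the vertical and the horizontal class of $\tau$. A class consists of a foreign token, or of two inner tokens of one tile, or of a side token and one inner token from each tile containing it.

\begin{lem}\label{lem:forest}
Distinct tiles at $v$ with the same vertical class have equal marginal second phases and different first phases. The transposed statement holds for horizontal classes. The graph with the classes as vertices, and with an edge from $A(\tau)$ to $B(\tau)$ for each tile $\tau$, is a forest.
\end{lem}
\begin{proof}
The first two statements hold because $h$ and $h'$ are injective. They imply that every tile in a cycle has both phases marginal. Two such tiles with the same vertical class have values of $h$ differing by $2$. Hence a tile in a cycle has species $1$ or $2$ and first phase $1$, or species $3$ or $4$ and first phase $12$. Two such tiles with the same horizontal class have values of $h'$ differing by $2$, so their species are $\{2,3\}$ or $\{1,4\}$. They must also have equal first phases, which is a contradiction.
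\end{proof}

Apart from Lemmas~\ref{lem:forest} and~\ref{lem:network}, our arguments are symmetric in the two directions. We state them for one direction and use them for both.

\subsection{The vertex groups}
Let $E$ and $F$ be the $\bF_2$-vector spaces with bases the vertical and the horizontal tokens. We view their elements as sets of tokens, which are \emph{even} or \emph{odd} according to cardinality.

Fix $v$, and let $\bar E,\bar F$ be the $\bF_2$-vector spaces on the vertical and the horizontal classes at $v$. For $e\in E$, let $\bar e\in\bar E$ be the sum of the classes of its active tokens, and let $|\bar e|$ be the number of classes in $\bar e$. Define $\bar f$ similarly for $f\in F$.

Let $\Omega=\bar F\times\{\text{vertical classes}\}$, with $\bar F$ acting by translation. We embed the active vertical tokens in $\Omega$ as follows. In each class $A$ choose one token, namely the side token if there is one, and send it to $(0,A)$. For each tile $\tau$ with $A(\tau)=A$, send the other vertical token of $\tau$ to $(B(\tau),A)$. This is injective by Lemma~\ref{lem:forest}. Map $E$ and $F$ to
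\[
V^1=\bF_2[\Omega]\rtimes\bar F
\]
by sending $e$ to its active part in $\bF_2[\Omega]$ and $f$ to $\bar f$. Define $V^2$ by exchanging the two directions. Let $V^3$ be the $\bF_2$-vector space on all inert tokens, and send $e,f$ to their inert parts. Finally, let
\[
V_v\leq V^1\times V^2\times V^3
\]
be the finite group generated by the images of $E$ and $F$. It depends only on $v$ modulo $4$.

By construction, $E$ and $F$ embed in $V_v$ with trivial intersection, the inert tokens are central, and the two parities extend to a homomorphism $V_v\to(\bZ/2)^2$. The product of the south, east, north and west tokens of a tile is trivial.

\begin{lem}\label{lem:relation}
Suppose that $efe'f'=1$ in $V_v$, where $e,e'\in E$ and $f,f'\in F$. Then $\bar e=\bar e'$ and $\bar f=\bar f'$. If $\bar f=0$, then $e=e'$. If $\bar f\neq0$, then each active token $t$ of $e$ satisfies one of the following.
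\begin{enumerate}
\item $\bar f=B(\tau)$ for a tile $\tau$ containing $t$, and $e'$ contains the other vertical token of $\tau$.
\item $\bar f=B(\tau)+B(\tau')$ for two tiles with the same vertical class, $t$ is the inner vertical token of $\tau$, and $e'$ contains that of $\tau'$. The pair $\{\tau,\tau'\}$ is determined by $\bar f$.
\end{enumerate}
\end{lem}
\begin{proof}
The relation in $V^3$ says that $e,e'$ have the same inert part. In $V^1$ it says that $\bar f=\bar f'$ and that translation by $\bar f$ takes the active part of $e$ to that of $e'$. The two cases list the ways in which two tokens in $\Omega$ can differ by a nonzero translation. The uniqueness in (2) follows from Lemma~\ref{lem:forest}.
\end{proof}

\subsection{The complex}
Let $\St_v$ be the complex with one square for each $g\in V_v$, all sharing a vertex, where $g,ge$ share their vertical edge at that vertex and $g,gf$ share their horizontal edge. Its link is the coset graph of $E,F$ in $V_v$, which is connected, bipartite and simple. The parities define a map from $\St_v$ onto the four unit squares at $v$, and this is the quotient by the left action of the kernel of $V_v\to(\bZ/2)^2$.

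The squares at a vertical edge of $\St_v$ through the center form an $E$-torsor. The stabilizer of the edge in this kernel acts on them as the even subgroup of $E$. The same holds for horizontal edges and $F$. For each edge of the torus $\bR^2/4\bZ^2$, choose a lift in the model at each end, and identify the two torsors by an isomorphism that respects the two sides of the edge. This defines a complex of finite groups over the torus, with trivial face groups and local developments $\St_v$. It is nonpositively curved, since the links have girth at least $4$. A nonpositively curved complex of groups is developable, with $\CAT(0)$ universal development \cite[III.$\mathcal C$.4.17]{BH99}.

Let $X$ be this development and $G$ the fundamental group. Then $G$ acts properly and cocompactly on $X$, and the following hold.
\begin{itemize}
\item There is a \emph{position} map $X\to\bR^2$ sending squares to unit squares. We call its second coordinate \emph{height}.
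\item Two distinct squares sharing a vertical (horizontal) edge have a nonzero \emph{label} in $E$ (in $F$). They have the same position exactly when the label is even.
\item The star of a vertex at position $v$ is $\St_v$, with its labels.
\item $G$ preserves labels and is transitive on the squares with a given position modulo $4$.
\end{itemize}

\begin{rmk}\label{rmk:extend}
Let $Z$ be a $\CAT(0)$ square complex with connected links, with positions and labels as above. Suppose that each star embeds in the corresponding $\St_v$, preserving labels and positions modulo $4$, with its link as an induced subgraph. Such a map from a star to $X$ is determined by the image of one square, and any square with the correct position modulo $4$ can be that image. Since $Z$ is simply connected, each choice extends uniquely to a convex embedding $Z\to X$.
\end{rmk}

\subsection{Pieces}
Subdivide each square of $X$ into a $13\times13$ \emph{block}, and multiply positions by $13$. The position of a vertex modulo $13$ gives its two \emph{phases}. The phase of a horizontal (vertical) line is the second (first) phase of its vertices. The lines of phase $0$ are the \emph{seams}, and the original vertices are the \emph{nodes}. The \emph{core} of a block is the union of its squares that do not meet a seam.

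Fix a species $\kappa$. Label the four edges at each vertex with nonzero phases $(k,l)$ by the tokens of the tile $(\kappa,k,l)$. These prescriptions agree at adjacent vertices. Give two squares that share an edge of a seam the label of the two original squares containing them.

Remark~\ref{rmk:extend} applies to this complex. Inside a block, the link is the $4$-cycle of a tile. At a vertex of a vertical seam other than a node, all horizontal edges have the same inert token $b$, and the link is the complete bipartite graph given by $E\times\langle b\rangle\leq V_v$. Horizontal seams are similar. At a node the link is unchanged, because $13v\equiv v$ modulo $4$.

\begin{defn}
A \emph{copy of species $\kappa$} is the image $Y=\phi(X)$ of one of the resulting embeddings $\phi$ of the subdivided complex, together with its phases.
\end{defn}

A square of $X$ lies in exactly one copy with prescribed species and prescribed phases for that square. In particular, each vertex $u$ is a node of exactly one copy $Y_u^\kappa$ of species $\kappa$. A copy contains every square of $X$ having an edge in one of its seams.

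We need one more kind of subcomplex. Let $I_y\leq E$ consist of the even sets of tokens $a(\sigma;y)$, and let $J_x\leq F$ consist of the even sets of tokens $b(\sigma;x)$. To the left, right, bottom and top sides of $[x,x+1]\times[y,y+1]$, assign either
\[
I_y,\ I_{y+1},\ J_{x+1},\ J_x\qquad\text{or}\qquad I_{y+1},\ I_y,\ J_x,\ J_{x+1}.
\]
At each corner, one of the two adjacent groups is central. So Remark~\ref{rmk:extend} embeds the product of the Bass--Serre trees of $I_y*I_{y+1}$ and $J_x*J_{x+1}$ in $X$, with all squares at the same position. We call the image a \emph{pinwheel}. It is a product of two trees without leaves, and it is determined by any two of its squares that share an edge.

\begin{defn}
A \emph{piece} is a copy or a pinwheel.
\end{defn}

\begin{rmk}\label{rmk:row}
If a piece carries a horizontal straight segment $\alpha$, then it contains a row along a segment parallel to $\alpha$. Indeed, the projection of $\alpha$ is a parallel straight segment in the piece. If it lies in a seam, then every row along it belongs to the piece. Otherwise the piece has such a row by construction.
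\end{rmk}

\section{Rectangles}\label{sec:rect}
\subsection{Labels in a rectangle}
Let $R$ be a rectangle in $X$. Each edge not in $\partial R$ has a label, namely that of its two squares in $R$. At a vertex not in $\partial R$, the vertical labels $e,e'$ and the horizontal labels $f,f'$ satisfy $efe'f'=1$. A label is \emph{null} at this vertex if its image in $\bar E$ or $\bar F$ vanishes, and \emph{admissible} if it has no foreign token. Null labels are admissible.

A vertex is \emph{regular} if $\bar e\neq0$ and $\bar f\neq 0$. A regular vertex is \emph{vertically double} if $|\bar e|=2$, and \emph{horizontally double} if $|\bar f|=2$. Lemma~\ref{lem:relation} gives the following at a regular vertex.
\begin{enumerate}
\item[(R1)] All four labels are admissible, and $|\bar e|,|\bar f|\leq2$. In each direction, at least one of the two labels contains an inner token.
\item[(R2)] If a horizontal label contains an inner token of the tile $\tau$, then $A(\tau)$ occurs in $\bar e$.
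\item[(R3)] If the vertex is horizontally double, then each vertical label has exactly one active token. This token is inner, and its tile has marginal second phase. In particular, the vertex is not vertically double.
\end{enumerate}

\begin{lem}\label{lem:edge}
Let $e$ be the label of a vertical edge of $R$ disjoint from $\partial R$.
\begin{enumerate}
\item The label $e$ is not null at both ends.
\item Suppose that $e$ is null at one end, and that a horizontal label at the other end has an active token. Then $e$ is a single side token, inert at the first end.
\item If both ends are regular, neither is vertically double, and $e$ contains an inner token, then $e$ is a single token.
\end{enumerate}
\end{lem}
\begin{proof}
In each case we may assume that $e$ is admissible at both ends; in (2) this follows from Lemma~\ref{lem:relation}. Let the ends have heights $y$ and $y+1$. The tokens of $e$ are then of three kinds: \emph{low} tokens $a(\sigma;y)$ and $t(\kappa,k,1;y)$, \emph{high} tokens $a(\sigma;y+1)$ and $t(\kappa,k,11;y)$, and \emph{middle} tokens $t(\kappa,k,l;y)$ with $2\leq l\leq 10$. At the upper end, each low or middle token of $e$ is active and is the only token of $e$ in its class. The same holds at the lower end for high and middle tokens.

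Suppose that $e$ is null at, say, the lower end. Then all its tokens are low, so $|\bar e|=|e|>0$ at the upper end. This proves (1). In (2) we also have $|e|\leq2$. If $|e|=2$, then the tokens are both side tokens or both inner, since $e$ is null at the lower end. So the tiles at the upper end with these two vertical classes all have the same second phase. By Lemma~\ref{lem:relation}(2), two of them have the same horizontal class, contrary to Lemma~\ref{lem:forest}. Hence $e$ is a single token, and it is inert where it is null.

In (3), $e$ has at most one low or middle token, and at most one high or middle token. If it has two tokens, then one is low and one is high. One of them is inner and hence active at both ends, so one end is vertically double.
\end{proof}

In particular, a label that contains an inner token and has one regular end is not null at the other end. Call an edge \emph{live} if both ends are regular and its label contains an inner token. Call it \emph{good} if, in addition, the label is a single token.

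\begin{lem}\label{lem:good}
A regular vertex at distance at least $20$ from $\partial R$ is within distance $10$ of a good edge.
\end{lem}
\begin{proof}
We first find a live edge within distance $2$. Suppose that there is none. By (R1), we can choose coordinates on $R$ so that the vertex is $(0,0)$ and the labels towards $(1,0)$ and $(0,1)$ contain inner tokens. These two neighbors are not regular. So the vertical labels are null at $(1,0)$, and the horizontal labels are null at $(0,1)$.

By Lemma~\ref{lem:edge}, the vertex $(1,1)$ is regular, and its labels towards $(1,0)$ and $(0,1)$ are single side tokens. Its label towards $(2,1)$ therefore contains an inner token, so the vertical labels are null at $(2,1)$. They are then not null at $(2,0)$. Thus the horizontal labels at $(2,0)$ are either null or belong to a regular vertex, and in both cases they are admissible.

The horizontal label does not change at $(1,0)$. So some inner token is foreign at neither $(0,0)$ nor $(2,0)$. But the vertical labels at $(1,0)$ are odd, so the positions of these two vertices differ by $2$. This is a contradiction.

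Now suppose that no edge within distance $10$ is good. By Lemma~\ref{lem:edge}(3), each live edge considered below is double in its own direction at one end. Let $pq$ be a live edge, say horizontal, with $p$ horizontally double. By (R1) and (R3), there is a square $pqq'p'$ in $R$ such that the labels of $pp'$ and $qq'$ contain inner tokens. They are not null at $p'$ and $q'$.

We claim that $q'$ is regular and not vertically double. If the label of $p'q'$ is null at $p'$, then $q'$ is regular and this label is a side token, so the claim follows from (R3). Otherwise $p'$ is regular and $pp'$ is live. Since $p$ is not vertically double, $p'$ is. By (R3), the edge $p'q'$ is then live, and it must be horizontally double at $q'$. This proves the claim.

It follows that $qq'$ is live and that $q$ is vertically double. The same argument, applied to $qq'$ in place of $pq$, shows that $q'$ is horizontally double. Thus the label of $p'q'$ is not a single token, and $p'$ is regular by Lemma~\ref{lem:edge}(2).

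The two tiles at $p$ in Lemma~\ref{lem:relation}(2) have the same marginal second phase, say $1$; the case $12$ is symmetric. Since the label of $pp'$ is admissible at $p'$, the vertex $p'$ is higher than $p$. By (R3), the label of $pq$ contains an inner token whose tile $\tau$ at $q$ has marginal first phase. Its tile at $p$ has first phase $2$ or $11$. The horizontal class of that tile belongs to no other tile and does not cancel in the label of $pq$. So it is one of the two tiles above, and $\tau$ has second phase $1$.

By (R2), the label of $qq'$ contains a token of $A(\tau)$. This token is not foreign at $q'$, so it is inner and its tile at $q'$ has second phase $2$. This contradicts (R3) at $q'$.
\end{proof}

\subsection{Filling a block}
\begin{lem}\label{lem:turn}
Let $pq$ be a good horizontal edge at distance at least $2$ from $\partial R$, whose token has tiles $\tau_p,\tau_q$ of second phase $l$. Suppose that $l'=l\pm1$ and the first phase of $\tau_p$ are interior. Then the vertical edge at $p$ in the direction of $l'$ is good, and is labeled by the corresponding token of $\tau_p$.
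\end{lem}
\begin{proof}
The label of $pq$ is odd, so exactly one square $pqq'p'$ of $R$ lies in the direction of $l'$. If the label of $pp'$ were null at $p'$, then by Lemma~\ref{lem:edge}(2) and (R2) it would be a side token of $\tau_p$ in that direction. There is no such token. The same applies to $qq'$. By Lemma~\ref{lem:edge}(1), one of $p',q'$ is regular.

Suppose that $p'$ is regular. By (R2) and Lemmas~\ref{lem:relation} and~\ref{lem:forest}, the label of $pp'$ contains a token $t$ of $\tau_p$. Since $t$ is not foreign at $p'$, it is the inner token in the direction of $l'$. Its tile at $p'$ has the same first phase as $\tau_p$, and so has no side token in the direction of $q'$. As before, the label of $p'q'$ is not null at $q'$, and $q'$ is regular. This argument is symmetric in $p$ and $q$. Hence both $p'$ and $q'$ are regular, and the label of $pp'$ contains $t$.

The vertex $p$ is not vertically double, by (R3). At $p'$, the class of $t$ does not cancel and belongs to a single tile, whose first phase is interior. So $p'$ is not vertically double either, and Lemma~\ref{lem:edge}(3) applies.
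\end{proof}

\begin{lem}\label{lem:step}
Let $R$ consist of two rows of length $3$ meeting along a segment $\lambda$. Suppose that one row lies in a copy $Y$, and that its two labeled edges lie on lines of interior phase.
\begin{enumerate}
\item If $\lambda$ has interior phase in $Y$, then $R\subset Y$.
\item If $\lambda$ has marginal phase and the two labels are side tokens with symbols $8$ and $9$, then $R$ lies in a copy $Y'$ in which $\lambda$ has the same phase and these edges lie on lines of interior phase.
\end{enumerate}
\end{lem}
\begin{proof}
At each of the two middle vertices of $\lambda$, the given label is a single active token. All tiles with its class have interior first phase; in (2), these phases are $8-h(\kappa)$ and $9-h(\kappa)$. Let $f$ be the label of the middle edge of $\lambda$. By Lemma~\ref{lem:edge}(1), one of its ends is regular. By Lemma~\ref{lem:relation}, the active tokens of $f$ there belong to the tiles just described, so they are inner. Hence the other end is regular too.

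By (R3), neither end is horizontally double. So $f$ is a single inner token, and its two tiles contain the given vertical tokens. In (1) these are the tiles of $Y$, and in (2) they determine $Y'$. Four of the six squares of $R$ now lie in the copy, and the other two follow by convexity.
\end{proof}

We say that a copy $Y$ is \emph{anchored} in $R$ if $R\cap Y$ contains a $3\times3$ rectangle whose four middle vertices have interior phases. In that case $R\cap Y$ is a rectangle, by convexity. A side of it that is not in $\partial R$ cannot be a seam, and it cannot have interior phase by Lemma~\ref{lem:step}(1). Therefore:
\begin{equation}\label{eq:sides}
\text{if $Y$ is anchored in $R$, then each side of $R\cap Y$ not in $\partial R$ has marginal phase.}
\end{equation}

\begin{cor}\label{cor:core}
If $R$ has a regular vertex at distance at least $100$ from $\partial R$, then $R$ contains the core of a block of some copy, at distance at least $50$ from $\partial R$.
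\end{cor}
\begin{proof}
Lemma~\ref{lem:good} gives a good edge. Two applications of Lemma~\ref{lem:turn} give a good edge whose two tiles have interior phases. Apply Lemma~\ref{lem:turn} at both of its ends, on the same side. This gives three consecutive squares of a copy, and Lemma~\ref{lem:step}(1) on both sides shows that the copy is anchored. Now use \eqref{eq:sides}.
\end{proof}

\subsection{Leaving a copy}
\begin{defn}
A horizontal straight segment $\omega$ is \emph{constant} if all labels in a row along $\omega$ equal one side token, which is inert at the vertices of $\omega$. Constant vertical segments are defined in the same way.
\end{defn}

\begin{lem}\label{lem:constant}
Let $\omega$ be a constant horizontal segment of length at least $5$. All rows along $\omega$ have the same labels, and their union is the parallel set of $\omega$. No piece carries $\omega$.
\end{lem}
\begin{proof}
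The first statement holds because the label $a$ is central. Suppose that a second row is attached along the opposite side of one of these rows. Consider four consecutive vertices in the middle of that side. The token $a$ is active there, so one of the two middle vertices is regular. One of its horizontal labels contains an inner token $s$, and the other end of that edge is then regular too. By (R2), both tiles of $s$ contain $a$. This is impossible, because $\sigma(\kappa,k)\neq\sigma(\kappa,k+1)$.

Labels in a pinwheel are even, and four consecutive labels in a row of a copy are never all equal. So the last statement follows from Remark~\ref{rmk:row}.
\end{proof}

\begin{lem}\label{lem:exit}
Suppose that $R$ contains the core of a block of a copy $Y=\phi(X)$. Let $\lambda$ be a horizontal side of $R\cap Y$ with at least three rows of $R$ beyond it. Then $\lambda$ runs across the full width of $R$. The parallel seam of $Y$ at distance one from $\lambda$, taken between its first and last nodes, is $\phi(\omega)$ for a constant segment $\omega$.
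\end{lem}
\begin{proof}
By \eqref{eq:sides}, $\lambda$ has marginal phase. Call the row of $Y$ between $\lambda$ and the seam its \emph{side row}; it need not lie in $R$. If $Y$ has species $\kappa$, define the \emph{index} of a vertex of $Y$ to be its first phase plus $h(\kappa)$, modulo $13$. Away from vertical seams, the index determines the label in the side row.

The columns of the given core include the indices $8$ and $9$. Apply Lemma~\ref{lem:step}(2) there, to the side row and the row of $R$ beyond $\lambda$. We get a copy $Y'\neq Y$, whose species $\kappa'$ must differ from $\kappa$. Two applications of Lemma~\ref{lem:step}(1) show that $Y'$ is anchored in $R$. The indices in $Y$ and $Y'$ agree at these vertices. Since phases change with positions, they agree on all of $Y\cap Y'$.

Let $\lambda'\subset\lambda$ be the maximal segment along which the row beyond $\lambda$ lies in $Y'$. The side rows of $Y$ and $Y'$ along $\lambda'$ share a square, so they coincide.

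Suppose that $\kappa,\kappa'\neq0$. The indices $8,\dots,12,0,1$ then have interior phase in both copies. By \eqref{eq:sides}, $\lambda'$ passes through the index $0$. There the two side rows have the different symbols $0_\kappa$ and $0_{\kappa'}$, a contradiction. So one of the two species is $0$. From the table of offsets, an index with marginal phase in one of the two copies is nonzero and has interior phase in the other.

Suppose that $\lambda'$ has an endpoint $z\notin\partial R$. Then one of $R\cap Y$ and $R\cap Y'$ has a vertical side through $z$. The two cases are alike, so assume it is $R\cap Y$. By \eqref{eq:sides}, $z$ has marginal first phase in $Y$. It therefore has interior first phase in $Y'$, and $R\cap Y'$ continues past $z$. Both copies prescribe the same side token at $z$, so the next square of the side row of $Y'$ lies in $Y$. Hence the next horizontal edge of $R$ at $z$ lies in $Y$, a contradiction.

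Thus $\lambda'$ runs across $R$. At the vertical seams of $Y$, the labels of the side row are prescribed by $Y'$. They all have the symbol $h(\kappa)$ if $\kappa\neq0$, and the symbol $0_{\kappa'}$ if $\kappa=0$. They are inert on the horizontal seam, whose height agrees modulo $4$ with that of $\omega$. So $\omega$ is constant.
\end{proof}

\begin{prop}\label{prop:flat}
There is a constant $K_0$ such that every rectangle, after $K_0$ rows or columns are removed from each side, lies in a piece.
\end{prop}
\begin{proof}
Suppose first that $R$ has a regular vertex at distance at least $100$ from $\partial R$. Take a copy $Y=\phi(X)$ as in Corollary~\ref{cor:core}. We show that no side $\lambda$ of $R\cap Y$ has three rows or columns of $R$ beyond it. Otherwise, say $\lambda$ is horizontal, and let $\omega$ be given by Lemma~\ref{lem:exit}. Its length is at least $5$, since $R$ has width at least $200$.

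Move from $\lambda$ towards the given core. The first row of cores that we meet in $R\cap Y$ lies next to the seam $\phi(\omega)$, so it comes from a row of $X$ along $\omega$. Let $\lambda^*$ be the line of marginal phase on its far side. If $\lambda^*$ is a side of $R\cap Y$, then Lemma~\ref{lem:exit} shows that the labels of this row of $X$ are inert on both of its sides. That is impossible. Otherwise $R\cap Y$ continues across the next seam, so a second row of $X$ is attached opposite to $\omega$. This contradicts Lemma~\ref{lem:constant}.

Now suppose that there is no such regular vertex, and consider the part of $R$ at distance at least $100$ from $\partial R$. At each corner of a square, one of its two edges has a null label. By Lemma~\ref{lem:edge}(1), each edge accounts for at most one corner. So the vertices with null vertical labels and those with null horizontal labels alternate as on a chessboard.

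Take two vertices of the first kind at distance $2$ on a vertical line. The label does not change at the vertex between them. A nonzero null label contains an inert or an inner token, so it is not admissible at a height differing by $2$. Hence the two vertices have the same height. Arguing in both directions, we see that all labels are even and all squares have the same position.

By Lemma~\ref{lem:edge}(2), a label now has no active token at the end where it is null, since otherwise a crossing label would be odd. So the labels lie in the groups $I_y,J_x$, in one of the two patterns defining a pinwheel. After a few more rows and columns are removed, $R$ lies in that pinwheel.
\end{proof}

\section{Projection between pieces}\label{sec:proj}
The next proposition plays the role that cyclonormality plays in \cite{Li26}: a long projection between distinct pieces runs along a periodic line.

\begin{prop}\label{prop:overlap}
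For each $\ell\geq5$ there is $n$ with the following property. Let $P\neq P'$ be pieces, and let $\alpha$ be a geodesic of length $n$ in $P\pf P'$. Then $P=\phi(X)$ is a copy, and there is a constant segment $\omega$ of length $\ell$ such that $\phi(\omega)$ lies within distance $n+13$ of $\alpha$ and every hyperplane crossing $\phi(\omega)$ crosses $\alpha$.
\end{prop}
\begin{proof}
Take $n$ large compared with $\ell$ and $K_0$. In a copy, each original hyperplane is replaced by $13$ hyperplanes at different positions, and a long geodesic crosses one such family entirely. The hyperplanes crossing a pinwheel have only two positions. So $P$ and $P'$ are of the same kind.

Suppose that both are pinwheels. The convex hull of $\alpha$ contains a long straight segment, with parallel set $\beta\times T$, say. The two pinwheels correspond to subtrees of $T$ without leaves, so some geodesic of $T$ has long subsegments in both. By Proposition~\ref{prop:flat}, a single piece contains large rectangles from both $P$ and $P'$. It must be a pinwheel, and so $P=P'$, a contradiction.

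Thus $P$ and $P'$ are copies. We claim that the convex hull of $\alpha$ contains a straight segment $\beta$ of length at least $n/2$. If $P\cap P'=\emptyset$, then $\alpha$ itself is straight by Theorem~\ref{thm:bridge}. Otherwise $P\pf P'=P\cap P'$.

If the copies had a common node $u$, then they would have different species. Each edge at $u$ has one continuation along the seam in each copy, and these continuations differ because their side tokens differ. The convex subcomplex $P\cap P'$ would then be the star of $u$, which is too small to contain $\alpha$. So there is no common node.

It follows that any horizontal and vertical edges at a vertex of $P\cap P'$ span a square. Hence $P\cap P'$ is a product of two trees, and the hull of $\alpha$ contains a horizontal or vertical geodesic $\beta$ of length at least $n/2$. If $\beta$ is not in a seam of both copies, then it is straight. If it is, then at each of its middle vertices, one of the copies shows that every square along $\beta$ continues to the next edge. This proves the claim.

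Say $\beta$ is horizontal, with parallel set $\beta\times T$. By Remark~\ref{rmk:row}, each copy contains a row of blocks parallel to $\beta$. The $11$ rows that meet the cores of these blocks form a path in $T$. By Lemma~\ref{lem:step}(1), its middle vertices have valence two. None of the $11$ rows of $P'$ lies in $P$, since an inner token on an edge that is in a seam of neither copy determines the species and the phases.

So some geodesic of $T$ contains both paths. In the corresponding rectangle $R$, the intersection $R\cap P$ has a side with at least $11$ rows beyond it. Lemma~\ref{lem:exit} gives a constant segment, which we shorten to length $\ell$. Its image under $\phi$ is parallel to a subsegment of $\beta$, and lies within distance $13$ of it by Lemma~\ref{lem:constant}.
\end{proof}

\begin{cor}\label{cor:near}
There is a constant $K\geq \max\{K_0,5\}$ such that a straight segment of length at least $K$ carried by a piece $P$ lies within distance $K$ of $P$.
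\end{cor}
\begin{proof}
The segment and its projection to $P$ are opposite sides of a rectangle with no square in $P$. If this rectangle is large in both directions, then by Proposition~\ref{prop:flat} most of it lies in a piece $P'\neq P$. Apply Proposition~\ref{prop:overlap} with $\ell=5$ to a parallel segment in $P'\pf P$. Then $P'=\phi(X)$ is a copy, and it contains a wide rectangle with a side parallel to $\phi(\omega)$. By Lemma~\ref{lem:constant}, such a rectangle has width at most $26$.
\end{proof}

We finish by showing that there are enough periodic overlaps. Call two copies \emph{linked} if they share a bi-infinite geodesic.

\begin{lem}\label{lem:network}
There is a constant $D$ such that for adjacent vertices $u,u'$, the copies $Y_u^1$ and $Y_{u'}^1$ are joined by a chain of at most $D$ copies, consecutive ones being linked by a geodesic that passes within distance $D$ of $u$.
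\end{lem}
\begin{proof}
Let $uu'$ be a horizontal edge with $u'$ to the right of $u$, and let $\kappa,\kappa'\neq0$ satisfy $h(\kappa')=h(\kappa)+1$. Choose a square containing the edge. Let $Y$ be the copy of species $0$ containing this square in which $u$ has phases $(h(\kappa),0)$.

Consider the bi-infinite row through this square whose labels are the side tokens inert at the height of $u$, with symbols
\[
\dots,\ 0_\kappa,\ 1,\ 2,\ \dots,\ 12,\ 0_\kappa,\ 1,\ 2,\ \dots
\]
from left to right and with $h(\kappa)$ at $u$. Any label is allowed on a seam, so this row lies in both $Y$ and $Y^\kappa_u$. Replacing $0_\kappa$ by $0_{\kappa'}$ gives a row in both $Y$ and $Y^{\kappa'}_{u'}$.

Thus a bounded chain lets us move one edge to the right while changing species along an arrow of $1\to2\to3\to4$. Using $h'$, we may move one edge up while changing species along an arrow of $2\to1\to3\to4$. Any vertex $w$ is the upper right corner of a square. From species $2$ at the lower left corner, the two routes around the square reach $Y_w^4$ and $Y_w^2$. From species $1$, they reach $Y_w^1$ and $Y_w^4$. Hence $Y_w^1$ and $Y_w^2$ are joined by a bounded chain for every $w$. The moves $1\to2$ and $2\to1$ now give the result.
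\end{proof}

\section{Divergence}\label{sec:div}
\subsection{The upper bound}
\begin{prop}\label{prop:upper}
The complex $X$ is one-ended, and $\delta_{1/2}(r)\leq r^{C\log r}$ for some $C$ and all large $r$.
\end{prop}
\begin{proof}
A finite connected edge-transitive simple graph has vertex connectivity equal to its minimal valence \cite{Wat70}. So each link of $X$ stays connected when two vertices are removed. Fix a vertex $o$. At any vertex, at most two edges lead closer to $o$. It follows that geodesics from $o$ can be extended. Moreover, if a middle vertex of a path is closest to $o$, then the path can be rerouted around it through vertices farther from $o$. Hence $X$ is one-ended and $\delta_{1/2}(r)$ is finite for every $r$.

Let $d(o,x)=d(o,y)=r$ with $r$ large. Apply Lemma~\ref{lem:network} along a path of length $2r$ from $x$ to $y$ through $o$. We get copies $P_1,\dots,P_j$, where $j=O(r)$, and bi-infinite geodesics $L_0,\dots,L_j$ with $L_{i-1}\cup L_i\subset P_i$. Each $L_i$ has a vertex $z_i$, with $d(z_{i-1},z_i)=O(1)$ and $d(o,z_i)\leq r+O(1)$. We may take $z_0=x$ and $z_j=y$.

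Choose $x_i\in L_i$ at distance $4r$ from $z_i$. The two rays of $L_0$ from $x$ cannot both meet $B(o,r/2)$. So we may assume that the segment $[x,x_0]\subset L_0$ avoids this ball, and likewise $[y,x_j]\subset L_j$.

Let $u_i$ be a node of $P_i$ nearest to $z_i$, and put $r'=\lceil4r/13\rceil$. Each of $x_{i-1},x_i$ is within bounded distance of a node of $P_i$ at distance $13r'$ from $u_i$. Since $P_i$ is a convex copy of $X$ scaled by $13$, these two nodes are joined outside $B(u_i,2r)$ by a path of length at most $13\,\delta_{1/2}(r')$. This path avoids $B(o,r/2)$. Concatenating, we obtain
\[
\delta_{1/2}(r)\leq C_1\,r\,\delta_{1/2}\big(\lceil4r/13\rceil\big)
\]
for some $C_1$ and all large $r$. Iterating $O(\log r)$ times gives the bound.
\end{proof}

\subsection{The lower bound}
Take $K$ from Corollary~\ref{cor:near} and put $m=K+2$. Take $n$ from Proposition~\ref{prop:overlap} for $\ell=3m$, and put $M=n+4m$.

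\begin{defn}
An \emph{obstacle} is a straight segment of length at most $M+2m+1$ such that removing $m$ edges from each end leaves a segment carried by no piece. A path $p$ is an \emph{$r$-detour} around a subcomplex $Z$ if $d(p,Z)\geq r$ and one of the following holds:
\begin{itemize}
\item (type 1) $Z$ is an obstacle, and $p$ crosses every hyperplane crossing $Z$;
\item (type 2) $Z$ is a piece, and $\diam\Pi_Z(p)\geq M$.
\end{itemize}
Let $\Delta_i(r)$ be the least length of an $r$-detour of type $i$, and let $\Delta=\min\{\Delta_1,\Delta_2\}$.
\end{defn}

These functions are nondecreasing and at least $1$. By Lemma~\ref{lem:constant}, a constant segment of length $3m$ is an obstacle.

\begin{lem}\label{lem:descent}
Let $P\neq P'$ be pieces, and let $\alpha$ be a geodesic of length at least $n$ in $P\pf P'$. Let $q$ be a path in $P$ that crosses all hyperplanes crossing $\alpha$, with $d(q,\alpha)\geq r$. If $r$ is large, then $|q|\geq\Delta_1(r/14)$.
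\end{lem}
\begin{proof}
Apply Proposition~\ref{prop:overlap} to a subsegment of $\alpha$ of length $n$, obtaining $P=\phi(X)$ and $\omega$. Send each vertex of $q$ to its nearest node and apply $\phi^{-1}$. The result is a path of length at most $|q|$ that crosses all hyperplanes crossing $\omega$. Its distance from $\omega$ is at least $r/13-O(1)$.
\end{proof}

\begin{prop}\label{prop:lower}
There is $c_0\in(0,1)$ such that $\Delta(r)\geq c_0\sqrt r\,\Delta(c_0r)$ for all large $r$.
\end{prop}
\begin{proof}
Let $p$ be an $r$-detour around $Z$, with $r$ large. In type 1, put $\beta=Z$. In type 2, let $\beta$ be a geodesic joining two vertices of $\Pi_Z(p)$ at distance $M$. In both cases, $p$ crosses every hyperplane $J$ that crosses $\beta$.

For each such $J$, choose an endpoint $x_J$ of an edge of $p$ dual to $J$. Let $\gamma_J$ be the geodesic from $\Pi_Z(x_J)$ to $x_J$. It lies in one side of the carrier of $J$, so it is straight. Its length is at least $r$. Fix one of these geodesics $\gamma$, and let $W_1,W_2,\dots$ be the hyperplanes it crosses, in order from $Z$. They are pairwise disjoint and do not cross $Z$.

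\medskip\noindent
\textbf{Step 1.} \textit{Showing that $p$ crosses $W_i$ for every $i\geq 2K+1$.}
It suffices to treat $i=2K+1$. If $p$ does not cross this hyperplane, then every hyperplane crossing $\beta$ crosses $W_1,\dots,W_{2K+1}$. Apply Theorem~\ref{thm:bridge} to the near side of the carrier of $W_1$ and the far side of the carrier of $W_{2K+1}$. We get a rectangle of width at least $2K+1$, whose far side crosses the same hyperplanes as $\beta$ and is at distance more than $K$ from $Z$.

In type 1, Proposition~\ref{prop:flat} now contradicts the definition of an obstacle. In type 2, the far side contradicts Corollary~\ref{cor:near}.

\medskip\noindent
\textbf{Step 2.} \textit{Dividing $\gamma$.}
In the part of $\gamma$ at distance between $2K+1$ and $r/8$ from $Z$, choose at least $\sqrt r/10$ edge-disjoint subsegments of length $\lceil\sqrt r\rceil$. Call one of them \emph{broken} if it contains an obstacle, or a segment of length $M$ carried by two distinct pieces.

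Suppose that one of them is not broken, and remove $m$ edges from each of its ends. Every subsegment of length $M+1$ in what remains is carried by a piece, and consecutive such pieces coincide. So either all the chosen subsegments are broken, or a single piece carries a subsegment of length at least $\sqrt r-2m$ in this part of $\gamma$.

\medskip\noindent
\textbf{Step 3.} \textit{The case in which all subsegments are broken.}
By Step 1, $p$ has edge-disjoint subpaths $p_i$, each crossing all the hyperplanes of one chosen subsegment. Each $p_i$ is at distance at least $7r/8$ from its subsegment. If that subsegment contains an obstacle, then $|p_i|\geq\Delta(r/2)$.

Otherwise it contains a segment of length $M$ carried by pieces $P\neq P'$. Let $\alpha\subset P\pf P'$ be its image under $\Pi_P\Pi_{P'}$. By Corollary~\ref{cor:near}, this is a parallel segment within distance $3K$. The path $q=\Pi_P(p_i)$ crosses all hyperplanes crossing $\alpha$.

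If $d(q,\alpha)\geq r/8$, then Lemma~\ref{lem:descent} gives $|p_i|\geq\Delta(r/112)$. If not, then $q$ has a subpath of diameter at least $M$ within distance $r/4$ of $\alpha$. The corresponding subpath of $p_i$ is an $(r/2)$-detour around $P$. Summing over $i$, we get
\begin{equation}\label{eq:gain}
|p|\geq c_1\sqrt r\,\Delta(c_1r)
\end{equation}
for a small constant $c_1>0$.

\medskip\noindent
\textbf{Step 4.} \textit{The case in which a piece carries a long subsegment.}
Let $P$ be this piece, and put $q=\Pi_P(p)$. We have $P\neq Z$, because the $W_i$ do not cross $Z$. By Step 1, $\diam q\geq\sqrt r-2m$. By Corollary~\ref{cor:near}, $d(P,Z)\leq r/8+K$.

Suppose that $d(q,Z)\leq r/4$. Then $q$ has a subpath of diameter at least $\sqrt r/2$ within distance $r/2$ of $Z$. It contains at least $\sqrt r/(3M)$ edge-disjoint subpaths of diameter at least $M$. The corresponding subpaths of $p$ are $(r/2)$-detours around $P$. So \eqref{eq:gain} holds again, after decreasing $c_1$.

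Suppose instead that $d(q,Z)>r/4$, and let $J$ be any hyperplane crossing $\beta$. The projection to $P$ of one endpoint of $\gamma_J$ lies on $q$. That of the other lies in $P\pf Z$, at distance $d(P,Z)$ from $Z$. Hence $P$ carries a subsegment of $\gamma_J$ of length at least $r/8-K$. By Corollary~\ref{cor:near}, the carrier of $J$ comes within distance $K$ of $P$.

The hyperplanes of a given direction crossing $\beta$ are nested. Therefore all of them cross $P$, except possibly the first and last $K+1$. In type 1 this contradicts the definition of an obstacle. In type 2, the geodesic $\alpha=\Pi_P(\beta)\subset P\pf Z$ has length at least $n$. The path $q$ crosses all its hyperplanes, and $d(q,\alpha)\geq r/8-K$. Lemma~\ref{lem:descent} gives $|p|\geq\Delta_1(c_1r)$, after decreasing $c_1$ once more.

\medskip\noindent
\textbf{Step 5.} \textit{Combining the estimates.}
We have shown that for all large $r$,
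\[
\Delta_1(r)\geq c_1\sqrt r\,\Delta(c_1r),\qquad
\Delta_2(r)\geq\min\big\{c_1\sqrt r\,\Delta(c_1r),\ \Delta_1(c_1r)\big\}.
\]
Substituting the first inequality into the second proves the proposition with $c_0=c_1^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\delta_\rho\leq\delta_{1/2}$ for $\rho\leq1/2$, Proposition~\ref{prop:upper} gives one-endedness and the upper bound.

For the lower bound, iterate Proposition~\ref{prop:lower} while the radius is at least $\sqrt r$. There are at least $\log r/(2\log(1/c_0))$ steps, and each contributes a factor of at least $c_0r^{1/4}$. So $\Delta(r)\geq r^{2c\log r}$ for some $c>0$ and all large $r$.

Take a constant segment of length $2r$ with midpoint $o$. A path joining its endpoints outside $B(o,\rho r)$ is a $(\rho r-3m)$-detour around a subsegment of length $3m$ containing $o$. Hence
\[
\delta_\rho(r)\geq\Delta(\rho r-3m)\geq r^{c\log r}
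\]
for all large $r$.
\end{proof}

\end{document}
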